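\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HK}{\mathsf P}
\newcommand{\CC}{\mathcal C}
\newcommand{\En}{\mathcal E}
\newcommand{\po}{\partial^{\omega}}
\newcommand{\one}{\mathbf 1}

\title[Heat kernel on percolation clusters of transitive graphs]{Anomalous heat-kernel decay on supercritical percolation clusters of transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the random walk on an infinite cluster of bond percolation on a transitive graph $G$, at any $p\in(p_c,1)$. When $G$ has exponential growth, we show that the quenched return probability satisfies
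\[
-\log\HK^{2n}_\omega(o,o)\asymp\inf_S\bigl(|\partial S|+\sqrt{n/|S|}\,\bigr),
\]
where $S$ runs over the finite subsets of $G$. The right-hand side is of order $n^{1/3}$ if $G$ is nonamenable and is $o(n^{1/3})$ otherwise. Thus the Varopoulos bound $e^{-cn^{1/3}}$, which holds on $G$, fails on the cluster precisely when $G$ is amenable. On the lamplighter group the true exponent is $(n/\log n)^{1/3}$. The proof rests on two geometric results. On every transitive graph, infinite clusters obey the anchored form of the isoperimetric inequality of $G$, with no logarithmic loss. On every transitive graph of superpolynomial growth, the chemical radius of a finite cluster has an exponential tail.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about motion in disordered media is how much of the behavior of a random walk survives a random perturbation of the underlying graph. Given conductances $\omega_{xy}=\omega_{yx}\ge0$ on the edges of a graph $G$, the walk in question has transition probabilities
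\begin{equation}
\HK_\omega(x,y)=\frac{\omega_{xy}}{\pi_\omega(x)},\qquad \pi_\omega(x)=\sum_y\omega_{xy}.
\end{equation}
For i.i.d.\ conductances with values in $\{0,1\}$, this is the simple random walk on a percolation cluster.

On $\Z^d$ the answer is well understood. Mathieu and Remy~\cite{MR} and Barlow~\cite{Barlow} showed that the return probability on the supercritical cluster decays like $n^{-d/2}$, as it does on the full lattice. Berger, Biskup, Hoffman and Kozma~\cite{BBHK} found that this can fail in $d\ge5$ if arbitrarily small positive conductances are allowed, and Biskup and Boukhadra~\cite{BB} extended their finding to $d=4$. The cause is a \emph{trap} guarded by weak edges. Traps made only of open and closed edges are too rare in $\Z^d$ to affect the return probability.

The corresponding problem on general transitive graphs belongs to the program of Benjamini, Lyons and Schramm~\cite{BLS}. The usual route to the heat kernel goes through isoperimetry. For clusters in $\Z^d$, short proofs of the relevant inequality appear in the appendix of~\cite{BBHK} and in Pete~\cite{Pete}, who also took up the question for other graphs. Graphs of polynomial growth were treated by Contreras, Martineau and Tassion~\cite{CMT}. For nonamenable graphs, Hermon and Hutchcroft~\cite{HH} proved that infinite clusters have anchored expansion. By a theorem of Vir\'ag~\cite{Virag}, the return probability is then at most $e^{-cn^{1/3}}$. This matches the cost of hiding in a one-dimensional pipe of length $n^{1/3}$.

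Recently, Diskin, Easo, Radhakrishnan, Sudakov and Tassion~\cite{DERST} found the volume tail of finite supercritical clusters on \emph{every} transitive graph. Combined with an argument of Hutchcroft~\cite{Hutchcroft}, adapted from~\cite{Pete}, this gives an anchored isoperimetric inequality that is weaker than that of $G$ by a logarithmic factor. This is enough for transience. It does not determine the heat kernel on amenable graphs of exponential growth, where the whole problem concerns logarithmic factors.

On such graphs one might expect the answer $e^{-\Theta(n^{1/3})}$ again. The Varopoulos bound~\cite{Var} says that the return probability on $G$ itself is at most $e^{-cn^{1/3}}$, and pipes contribute the same order. There is, however, a better trap. Take a finite set $S$, close its boundary, and connect the large cluster inside it to the outside by a pipe of length $\ell$. This pattern has probability $e^{-O(|\partial S|+\ell)}$, so under exponential growth it should occur within distance $O(|\partial S|+\ell)$ of the origin. It holds the walk for a time of order $\ell|S|$. The total cost of using it up to time $n$ is thus
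\begin{equation}\label{heur}
\exp\Bigl\{-O\Bigl(|\partial S|+\ell+\frac n{\ell|S|}\Bigr)\Bigr\}.
\end{equation}
If $G$ is amenable, we can have $|S|\gg|\partial S|$, and this beats every pipe.

The purpose of this paper is to prove that the best strategy of this form determines the quenched return probability on all transitive graphs of exponential growth, throughout the supercritical phase. In particular, ordinary Bernoulli percolation produces anomalous decay, and it does so exactly on the amenable graphs in this class.

\section{Main results}

Let $G=(V,E)$ be an infinite, connected, vertex-transitive graph of finite degree $D$, with origin $o$, graph distance $d(\cdot,\cdot)$ and balls $B(x,r)$. Fix $\alpha\in(0,1]$. Under $\PP$, the conductances $(\omega_b)_{b\in E}$ are i.i.d.\ with values in $\{0\}\cup[\alpha,1]$. An edge $b$ is \emph{open} if $\omega_b>0$, and we always assume that
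\begin{equation}
p:=\PP(\omega_b>0)\in(p_c(G),1).
\end{equation}
We write $\CC_x$ for the open cluster of $x$, $\CC_\infty$ for the union of the infinite clusters, and $\theta=\PP(o\in\CC_\infty)$. The \emph{chemical} distance is the distance along open edges, and $B_\omega(x,r)$ denotes its balls. A set is \emph{$\omega$-connected} if the open edges inside it connect it. The edge boundary of $S$ is $\partial S$, and its open part is $\po S$. Constants $c,C\in(0,\infty)$ depend only on $G$, $p$ and $\alpha$.

The isoperimetry of $G$ is recorded by
\begin{equation}
\Phi(m)=\min\bigl\{|\partial S|\colon m\le|S|<\infty\bigr\},\qquad h(v)=\min_{1\le m\le v}\frac{\Phi(m)}m .
\end{equation}
We say that $G$ has \emph{exponential growth} if $|B(o,r)|\ge e^{cr}$ for all $r$, and \emph{superpolynomial growth} if $r^{-k}|B(o,r)|\to\infty$ for every $k$. The inequality of Coulhon and Saloff-Coste, in its version for transitive graphs (see~\cite{LMS} or \cite[Chapter~10]{LP}), states that $|\partial S|\ge|S|/(2r)$ whenever $|B(o,r)|\ge2|S|$. Hence
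\begin{equation}\label{CSC}
\Phi(m)\ge\begin{cases}c\,m/\log(2m),&\text{for exponential growth},\\ c_\epsilon\,m^{1-\epsilon}\ \text{ for all }\epsilon>0,&\text{for superpolynomial growth}.\end{cases}
\end{equation}
Optimizing \eqref{heur} over $\ell$ and $S$ leads to the quantity
\begin{equation}
L(n)=\min\Bigl\{|\partial S|+\sqrt{n/|S|}\colon S\subset V,\ 0<|S|<\infty\Bigr\}.
\end{equation}
Our principal result is the following:

\begin{theorem}\label{thm1}
Suppose $G$ has exponential growth. For almost every $\omega\in\{o\in\CC_\infty\}$ and all $n\ge n_0(\omega)$,
\begin{equation}
e^{-CL(n)}\le\HK_\omega^{2n}(o,o)\le e^{-cL(n)}.
\end{equation}
\end{theorem}

Taking $S$ to be a path shows that $L(n)\le Cn^{1/3}$. If $G$ is nonamenable, then $L(n)\ge cn^{1/3}$, and we recover the order known from \cite{HH,Virag}. If $G$ is amenable, then for each $a>0$ there is a finite set with $|\partial S|\le a|S|$. Disjoint unions of its copies give $L(n)\le3(an)^{1/3}$ for large $n$. Therefore, for graphs of exponential growth, almost surely on $\{o\in\CC_\infty\}$,
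\begin{equation}
G\text{ is amenable}\quad\Longleftrightarrow\quad\lim_{n\to\infty}n^{-1/3}\log\HK^{2n}_\omega(o,o)=0.
\end{equation}
More explicitly, if $\Phi(m)\asymp m(\log m)^{-\beta}$, then $L(n)\asymp n^{1/3}(\log n)^{-\beta/3}$. Polycyclic groups of exponential growth have $\beta=1$ (Pittet~\cite{Pittet}), and the lamplighter group $\Z_2\wr\Z^k$ has $\beta=1/k$ (Erschler~\cite{Erschler}). On $\Z_2\wr\Z$, for instance, the return probability is $\exp\{-\Theta((n/\log n)^{1/3})\}$ for every $p\in(p_c,1)$.

The upper bound holds more generally. Let
\begin{equation}
M(n)=\sup_{v\ge1}\,\min\bigl\{\log v,\ n\,h(v)^2\bigr\}.
\end{equation}
This is the exponent that the classical isoperimetric method yields for the return probability on $G$ itself.

\begin{theorem}\label{thm2}
Suppose $G$ has superpolynomial growth. For almost every $\omega\in\{o\in\CC_\infty\}$ and all $n\ge n_0(\omega)$,
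\begin{equation}
\HK_\omega^{2n}(o,o)\le\exp\bigl\{-c\min\{L(n),M(n)\}\bigr\}.
\end{equation}
\end{theorem}

Under exponential growth, the choice $v=\exp(n^{1/3})$ gives $M(n)\ge cn^{1/3}$. So Theorem~\ref{thm2} contains the upper bound in Theorem~\ref{thm1}. We do not claim that Theorem~\ref{thm2} is sharp for graphs of intermediate growth.

Two geometric facts lie behind these bounds. For $Z\subset V$ and a finite set $W\subset V\setminus Z$, let
\begin{equation}
\Phi_Z(W)=\min\bigl\{|\partial S|\colon W\subset S\subset V\setminus Z,\ |S|<\infty\bigr\}.
\end{equation}
This is the least number of edges of $G$ needed to separate $W$ from $Z$ and from infinity.

\begin{theorem}\label{thm3}
Let $G$ be any transitive graph. There are $c_1>0$ and $C<\infty$ such that, for all $Z\subset V$ and $n\ge1$, the following holds with probability at least $1-Ce^{-c_1n}$: every finite $\omega$-connected set $W\subset V\setminus Z$ with $o\in W$ and $\Phi_Z(W)\ge n$ satisfies
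\begin{equation}\label{iso}
|\po W|\ge c_1\Phi_Z(W).
\end{equation}
\end{theorem}

Since $\Phi_\emptyset(W)\ge\Phi(|W|)$, infinite clusters satisfy the anchored isoperimetric inequality with the profile of $G$ itself. The case $Z=\emptyset$, $\po W=\emptyset$ is the main estimate of~\cite{DERST},
\begin{equation}\label{vol}
\PP(m\le|\CC_o|<\infty)\le Ce^{-c\Phi(m)},
\end{equation}
and our proof uses the exploration introduced there. The new ingredient, which removes the logarithm, is a bound on the number of \emph{important cuts} borrowed from the theory of parameterized algorithms~\cite{Marx,CLL}.

Isoperimetry alone cannot give Theorem~\ref{thm1}. A pipe of length $R$ may be coiled inside a set with only $R/\log R$ boundary edges, and we must show that it still costs $e^{-cR}$.

\begin{theorem}\label{thm4}
Suppose $G$ has superpolynomial growth. For all integers $R\ge1$,
\begin{equation}\label{ball}
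\PP\bigl(\CC_o\not\subset B_\omega(o,R-1),\ |B_\omega(o,2R)|\le R^2/100\bigr)\le Ce^{-cR}.
\end{equation}
Consequently,
\begin{equation}\label{rad}
\PP\bigl(\CC_o\not\subset B_\omega(o,R-1),\ |\CC_o|<\infty\bigr)\le Ce^{-cR}.
\end{equation}
\end{theorem}

The analogue of \eqref{rad} for the distance in $G$ is proved in~\cite{DERST}. Our proof of \eqref{ball} applies Theorem~\ref{thm3} with a sparse random set $Z$, which is why general target sets appear there.

We derive Theorem~\ref{thm2} in Sect.~\ref{sec3} and the lower bound of Theorem~\ref{thm1} in Sect.~\ref{sec4}. Theorems~\ref{thm3} and~\ref{thm4} are proved in Sects.~\ref{sec5} and~\ref{sec6}, which do not depend on Sects.~\ref{sec3} and~\ref{sec4}.

\section{Heat-kernel upper bounds}\label{sec3}

In this section $G$ has superpolynomial growth. We single out a set of regular sites on which a Faber--Krahn inequality holds, and show that the walk rarely leaves it. We write $P_{\omega,o}$ for the law of the walk $(X_k)$ started at $o$, and
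\[
\En(f)=\sum_{\{x,y\}\in E}\omega_{xy}\bigl(f(x)-f(y)\bigr)^2 .
\]
Note that $\alpha\le\pi_\omega\le D$ on $\CC_\infty$.

\subsection{Regular sites}
For an integer $\ell$, let $N(\ell)=\max\{|S|\colon|\partial S|\le\ell\}$. By \eqref{CSC}, we have $1\le N(\ell)\le\ell^2/100$ for all $\ell\ge\ell_0$. Let $U_\ell$ be the set of $x\in\CC_\infty$ such that
\begin{enumerate}
\item[(1)] every finite $\omega$-connected $W\ni x$ with $|W|>N(\ell)$ has $|\po W|\ge c_1\Phi(|W|)$, and
\item[(2)] $|B_\omega(x,2\ell)|>N(\ell)$.
\end{enumerate}
A set with more than $N(\ell)$ sites has $\Phi_\emptyset(W)>\ell$. So Theorems~\ref{thm3} and~\ref{thm4} give
\begin{equation}\label{irr}
\PP(o\in\CC_\infty\setminus U_\ell)\le Ce^{-c\ell},\qquad\ell\ge\ell_0.
\end{equation}

\begin{lemma}\label{FK}
If $f\ge0$ is supported on at most $v$ sites of $U_\ell$, then
\begin{equation}
\sum_x\pi_\omega(x)f(x)^2\le C\bigl(h(v)^{-2}+\ell N(\ell)\bigr)\En(f).
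\end{equation}
\end{lemma}

\begin{proof}
Abbreviate $N=N(\ell)$. For $x\in\CC_\infty$, let $g(x)$ be the maximum of $\min_Wf$ over all $\omega$-connected $W\ni x$ with $|W|=N+1$, and set $g=0$ elsewhere. Then $0\le g\le f$, and $\{g>t\}$ is the union of those open components of $\{f>t\}$ that have more than $N$ sites.

If $\{x,y\}$ is open, then $g(y)\ge\min\{g(x),f(y)\}$. So $g(x)>g(y)$ forces $g(y)=f(y)$, and hence $g(x)-g(y)\le f(x)-f(y)$. It follows that $\En(g)\le\En(f)$. By (1), each level set $\{g>t\}$ has at least $c_1h(v)|\{g>t\}|$ open boundary edges. The co-area formula and the Cauchy--Schwarz inequality give
\[
c_1h(v)\sum_xg(x)^2\le\sum_{\{x,y\}\text{ open}}|g(x)^2-g(y)^2|\le C\En(g)^{1/2}\Bigl(\sum_xg(x)^2\Bigr)^{1/2}.
\]
Thus $\sum g^2\le Ch(v)^{-2}\En(f)$.

If $f(x)>g(x)$, let $W_x$ be the open component of $x$ in $\{f>g(x)\}$. Then $|W_x|\le N$. By (2), an open path of length at most $2\ell$ leads from $x$ out of $W_x$. Its first site outside $W_x$ has $f\le g(x)$. Hence
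\[
\bigl(f(x)-g(x)\bigr)^2\le\frac{2\ell}\alpha\sum_{\{y,z\}\cap W_x\ne\emptyset}\omega_{yz}\bigl(f(y)-f(z)\bigr)^2 .
\]
The sets $W_x$ that contain a given site are nested, and $x\in W_x$. So at most $N$ values of $x$ have this property. Summing over $x$ yields $\sum(f-g)^2\le C\ell N\En(f)$.
\end{proof}

\subsection{Proof of the upper bound}
Let $\HK_{\omega,\ell}$ be the kernel $\HK_\omega$ killed outside $U_\ell$, with $\HK^k_{\omega,\ell}(o,\cdot)=0$ if $o\notin U_\ell$.

\begin{proposition}\label{killed}
Suppose $G$ is also amenable. For $\ell\ge\ell_0$ and $v,n\ge1$,
\begin{gather}
\EE\bigl[\one_{\{o\in\CC_\infty\}}P_{\omega,o}(X_k\notin U_\ell\text{ for some }k\le2n)\bigr]\le Cne^{-c\ell},\label{exit}\\
\HK^{2n}_{\omega,\ell}(o,o)\le C\exp\Bigl\{-\frac{cn}{h(v)^{-2}+\ell N(\ell)}\Bigr\}+\frac Cv .\label{nash}
\end{gather}
\end{proposition}

\begin{proof}
Amenable transitive graphs are unimodular and so obey the mass-transport principle \cite[Chapter~8]{LP}. Together with reversibility, this gives
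\[
\EE\bigl[\pi_\omega(o)\one_{\{o\in\CC_\infty\}}P_{\omega,o}(X_k\notin U_\ell)\bigr]=\EE\bigl[\pi_\omega(o)\one_{\{o\in\CC_\infty\setminus U_\ell\}}\bigr].
\]
Now \eqref{exit} follows from \eqref{irr}.

For \eqref{nash} we use Nash's argument. Assume $o\in U_\ell$ and set
\[
f_t=e^{-t(I-\HK_{\omega,\ell})}\one_o/\pi_\omega(o),\qquad u(t)=\sum_x\pi_\omega(x)f_t(x)^2 .
\]
Then $u'=-2\En(f_t)$ and $\sum\pi_\omega f_t\le1$. With $s=1/(\alpha v)$, the function $(f_t-s)_+$ is supported on at most $v$ sites, and $f_t^2\le(f_t-s)_+^2+2sf_t$. Lemma~\ref{FK} gives $u\le\En(f_t)/\lambda+2s$, where $1/\lambda=C(h(v)^{-2}+\ell N(\ell))$. Therefore $u(t)\le\alpha^{-1}e^{-2\lambda t}+2s$.

Finally, $\pi_\omega(o)u(n/2)$ is the average of $\HK^k_{\omega,\ell}(o,o)$ over a Poisson variable $k$ of mean $n$. This variable is even and at most $2n$ with probability at least $c$. Since $\HK^{2j}_{\omega,\ell}(o,o)$ is nonincreasing in $j$ by the spectral theorem, \eqref{nash} follows.
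\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
If $G$ is nonamenable, then infinite clusters have anchored expansion, by \cite{HH} or Theorem~\ref{thm3}. Vir\'ag's theorem~\cite{Virag} states that, on a graph with anchored expansion, bounded degrees and conductances in $[\alpha,1]$,
\begin{equation}\label{virag}
\sup_x\HK_\omega^n(o,x)\le e^{-cn^{1/3}}\qquad\text{for all large }n,
\end{equation}
where $c$ depends only on these bounds and on the expansion constant. As $L(n)\le Cn^{1/3}$, this settles the nonamenable case.

Let $G$ be amenable. By \eqref{CSC}, $L(n)\ge cn^{1/4}$ and $M(n)/\log n\to\infty$. Take $\ell=\lfloor L(n)/2\rfloor$. Every $S$ with $|\partial S|\le\ell$ satisfies $\sqrt{n/|S|}\ge\ell$, and so $\ell N(\ell)\le n/\ell$. Choosing $v$ nearly optimal in $M(n)$, we get from Proposition~\ref{killed} that
\[
\EE\bigl[\one_{\{o\in\CC_\infty\}}\HK^{2n}_\omega(o,o)\bigr]\le C\exp\bigl\{-c\min\{L(n),M(n)\}\bigr\}.
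\]
Markov's inequality and the Borel--Cantelli lemma complete the proof.
\end{proof}

\section{Traps and slow decay}\label{sec4}

Here $G$ has exponential growth. We first build the trap described in the introduction. We then show that some copy of it can be reached from the origin at an acceptable cost.

\subsection{Construction of a trap}
The body of the trap must be connected. Requiring this changes $L(n)$ only by a constant factor:

\begin{lemma}\label{conn}
For every finite nonempty $S^*$ there is a finite connected $S$ with $|S|\ge|S^*|$ and $|\partial S|\le2|\partial S^*|$.
\end{lemma}

\begin{proof}
Let $S_0$ minimize the ratio $a=|\partial S_0|/|S_0|$ among nonempty sets of size at most $|S^*|$. We may take $S_0$ connected. Start with $S=S_0$. While $|S|<|S^*|$, add to $S$ an automorphic image $S_0'$ of $S_0$ that contains an outer neighbor of $S$. Since
\[
|\partial(S\cup S_0')|\le|\partial S|+|\partial S_0'|-|\partial(S\cap S_0')|\le|\partial S|+a|S_0'\setminus S|,
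\]
the bound $|\partial S|\le a|S|$ is preserved. The final set is connected and has fewer than $2|S^*|$ sites.
\end{proof}

The first part of the next lemma uses an argument of Easo, Severo and Tassion~\cite{EST}.

\begin{lemma}\label{blob}
Let $S$ be finite and connected, and let $x,y\in S$. With probability at least $e^{-C|\partial S|}$, the open cluster of $x$ inside $S$ contains $y$ and has at least $\theta|S|/2$ sites. Moreover, $d(x,y)\le C_1|\partial S|$ for a constant $C_1$.
\end{lemma}

\begin{proof}
All connections below are inside $S$. Let $T$ consist of $y$ and the sites of $S$ with a neighbor outside $S$. Every site of $S$ is connected to $T$ with probability at least $\theta$.

Put $x_1=x$. Suppose some site is connected to $\{x_1,\dots,x_i\}$ with probability less than $\theta/2$. Following a path from $x$ to that site and using Harris' inequality, we find a site $x_{i+1}$ for which this probability lies in $[p\theta/2,\theta/2)$. Continue until no such site remains, ending with $x_k$.

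Each $x_i$ is connected to $T$, and to none of its predecessors, with probability at least $\theta/2$. At most $|T|$ of these events can occur together, so $k\le2|T|/\theta$. By Harris' inequality, all of $T$ is connected to $x$ with probability at least $(p\theta/2)^k(\theta/2)^{|T|}$. With probability at least $\theta/2$, at least $\theta|S|/2$ sites are connected to $T$. One more use of Harris' inequality gives the first claim.

Closing $\partial S$ now shows that $\PP(y\in\CC_x,\,|\CC_x|<\infty)\ge e^{-C|\partial S|}$. Comparison with \eqref{rad} gives the second claim.
\end{proof}

Let $S$ be finite and connected, let $\ell\ge|\partial S|$ be a large integer, and let $d(y,S)=\ell$. Fix a geodesic $y=x_0,x_1,\dots,x_\ell\in S$. We say that $\omega$ has an \emph{$S$-trap at $y$} if
\begin{enumerate}
\item[(1)] the edges of the geodesic are open,
\item[(2)] all other edges in $\partial S$ or incident with $x_1,\dots,x_{\ell-1}$ are closed, and
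\item[(3)] the open cluster of $x_\ell$ inside $S$ has at least $\theta|S|/2$ sites.
\end{enumerate}
This event depends only on edges with an endpoint at distance less than $\ell$ from $S$. By Lemma~\ref{blob}, its probability is at least $e^{-C\ell}$.

\begin{lemma}\label{hold}
If $\omega$ has an $S$-trap at $y$, then for all $k\ge0$,
\begin{equation}
\HK_\omega^{2k}(x_1,x_1)\ge\exp\Bigl\{-C\ell-\frac{Ck}{\ell|S|}\Bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $T$ be the union of $\{x_1,\dots,x_{\ell-1}\}$ and the cluster in (3). Its only open boundary edge is $\{x_0,x_1\}$, and $|T|\le e^{C\ell}$ by Lemma~\ref{blob}. Let $1-\lambda$ be the top eigenvalue of $\HK_\omega$ killed outside $T$. Let $\psi\ge0$ be its eigenfunction, with $\sum\pi_\omega\psi^2=1$.

The test function equal to $i/\ell$ at $x_i$ and to $1$ on the cluster shows that $\lambda\le C/(\ell|S|)\le1/2$. In the other direction, $\lambda=\En(\psi)\ge\alpha\max\psi^2/|T|\ge c|T|^{-2}$. Summing the eigenvalue equation against $\pi_\omega$ gives
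\[
\omega_{x_0x_1}\psi(x_1)=\lambda\sum_x\pi_\omega(x)\psi(x)\ge\frac\lambda{\max\psi}\ge\lambda\sqrt\alpha .
\]
So $\psi(x_1)\ge e^{-C\ell}$. The spectral decomposition of the killed kernel gives $\HK^{2k}_\omega(x_1,x_1)\ge\pi_\omega(x_1)\psi(x_1)^2(1-\lambda)^{2k}$, which proves the claim.
\end{proof}

\subsection{Proof of the lower bound}
To meet a trap, the walk must have access to many sites. Given $c_2>0$, call $\omega$ \emph{$(n,a)$-spread} if there is a set of paths of length $n-1$ from $o$ with the following two properties. Its $P_{\omega,o}$-probability is at least $a$, and the paths in it that end at any given site have total probability at most $e^{-c_2n^{1/3}}$.

\begin{lemma}\label{spread}
There is $c_2>0$ such that almost every $\omega\in\{o\in\CC_\infty\}$ is $(n,1/2)$-spread for all large $n$.
\end{lemma}

\begin{proof}
For nonamenable $G$ this follows from \eqref{virag}. For amenable $G$, take the paths that stay in $U_\ell$, where $\ell=\lfloor n^{1/10}\rfloor$. By \eqref{exit} and the Borel--Cantelli lemma, their total probability is eventually at least $1/2$. For $v=\exp(n^{1/3})$ we have $h(v)^{-2}+\ell N(\ell)\le Cn^{2/3}$. It remains to apply \eqref{nash} and the reversibility bound $\HK^m_{\omega,\ell}(o,x)^2\le C\HK^{2m}_{\omega,\ell}(o,o)$.
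\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Only the lower bound is left. By Lemma~\ref{spread} and the Borel--Cantelli lemma, it is enough to prove that, for large $n$,
\begin{equation}\label{goal}
\PP\bigl(\omega\text{ is $(n,1/2)$-spread},\ \HK^{2n}_\omega(o,o)<e^{-CL(n)}\bigr)\le Cn^{-3}.
\end{equation}
We will resample the environment in a sparse family of cells and show that one of the cells becomes an accessible trap.

\smallskip\noindent\emph{Choice of the shape.}
Let $\epsilon>0$ be a constant to be fixed below. There are a connected set $S$ and an integer $\ell$ with
\begin{equation}\label{shape}
|\partial S|\le\ell,\qquad cn^{1/4}\le\ell\le\epsilon n^{1/3},\qquad\ell+\frac n{\ell|S|}\le C_\epsilon L(n).
\end{equation}
Indeed, if $L(n)\le\epsilon n^{1/3}/3$, apply Lemma~\ref{conn} to a minimizer in $L(n)$ and take $\ell=\lceil2L(n)\rceil$. Otherwise take $\ell=\lfloor\epsilon n^{1/3}\rfloor$ and let $S$ be a path with $\lfloor\ell/D\rfloor$ sites. For large $n$, any fixed power of $n$ is at most $e^\ell$.

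For each $z\in V$, fix an automorphic image $S_z\ni z$ of $S$. The \emph{cell} of $z$ is the set of edges with an endpoint at distance less than $\ell$ from $S_z$. By Lemma~\ref{blob}, it lies in $B(z,r)$ with $r=(C_1+1)\ell$. Put $v_*=|B(o,2r)|\le e^{C\ell}$.

\smallskip\noindent\emph{Resampling.}
Independently for each $z$, and independently of $\omega$, we do three things. We mark $z$ with probability $\rho=n^{-4}/v_*$. We choose a uniform site $y_z$ at distance $\ell$ from $S_z$. We sample an environment $\omega^z$ with law $\PP$.

On an edge in the cell of a marked site, let $\omega'$ agree with $\omega^z$ for the first such site $z$ in a fixed enumeration. Elsewhere let $\omega'=\omega$. Given the marks, both $\omega$ and $\omega'$ have law $\PP$, so it suffices to prove \eqref{goal} for $\omega'$.

A given path with at most $n$ sites comes within distance $2r$ of a mark with probability at most $nv_*\rho=n^{-3}$. A path that does not has the same probability in $\omega$ and in $\omega'$. By Markov's inequality, the probability that $\omega'$ is $(n,1/2)$-spread while $\omega$ is not $(n,1/4)$-spread is at most $4n^{-3}$. From now on we condition on an $(n,1/4)$-spread $\omega$.

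\smallskip\noindent\emph{Choice of the endpoints.}
Let $A$ be a large constant, chosen below independently of $\epsilon$, and set $\epsilon=c_2/(2A)$. At most $e^{A\ell}$ sites $x$ have $\HK_\omega^{n-1}(o,x)>e^{-A\ell}$. Since $\omega$ is spread and $A\ell\le c_2n^{1/3}/2$, the time
\[
\sigma=\inf\{j\colon\HK^j_\omega(o,X_j)\le e^{-A\ell}\}
\]
is less than $n$ with probability at least $1/8$. In one step, $\HK_\omega^j(o,X_j)$ can drop at most by the factor $\alpha/D$. Hence there is $j<n$ such that the set
\[
\mathcal X=\bigl\{z\notin B(o,r)\colon(\alpha/D)e^{-A\ell}\le\HK_\omega^j(o,z)\le e^{-A\ell}\bigr\}
\]
satisfies $\HK^j_\omega(o,\mathcal X)\ge1/(8n)-v_*e^{-A\ell}\ge1/(16n)$. Also $|\mathcal X|\le Ce^{A\ell}$.

\smallskip\noindent\emph{Finding a trap.}
Let $\gamma$ be a path of length $j$ from $o$ to some $z\in\mathcal X$, and let $\nu(\gamma)$ be its $P_{\omega,o}$-probability. Since $d(o,S_z)>\ell$, the path has a first site $y(\gamma)$ at distance $\ell$ from $S_z$. Let $E_\gamma$ be the event that $z$ is marked, that $y_z=y(\gamma)$, and that $\omega^z$ has an $S_z$-trap at $y_z$. Set
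\[
Y=\sum_\gamma\nu(\gamma)\one_{E_\gamma}.
\]
Each $E_\gamma$ has probability at least $\rho v_*^{-1}e^{-C\ell}$. So $\EE Y\ge e^{-C_2\ell}$, with $C_2$ independent of $A$ and $\epsilon$. Fix $A\ge C_2+1$.

Grouping the paths by their endpoints writes $Y$ as a sum of independent variables with values in $[0,e^{-A\ell}]$. Chebyshev's inequality gives $\PP(Y<\EE Y/2)\le4e^{-\ell}$.

Call $\gamma$ \emph{blocked} if it comes within distance $2r$ of a marked site other than its endpoint. This has probability at most $n^{-3}$ and is independent of $E_\gamma$. So blocked paths contribute more than $\EE Y/4$ to $Y$ with probability at most $4n^{-3}$.

Outside these two exceptional events, unblocked paths contribute at least $\EE Y/4$. Suppose $\gamma$ is unblocked and $E_\gamma$ occurs. Then $\omega'$ has a trap at $y(\gamma)$, and the part of $\gamma$ up to $y(\gamma)$ has the same probability in $\omega'$ as in $\omega$. There are at most $|\mathcal X|$ such sites $y(\gamma)$. For one of them, say $y$, and some $i<n$,
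\[
\HK^i_{\omega'}(o,y)\ge\frac{\EE Y}{4n|\mathcal X|}\ge e^{-C\ell}.
\]
Let $x_1$ be the neighbor of $y$ in the trap. By reversibility and Lemma~\ref{hold},
\[
\HK^{2n}_{\omega'}(o,o)\ge c\,\HK^{i+1}_{\omega'}(o,x_1)^2\,\HK_{\omega'}^{2(n-i-1)}(x_1,x_1)\ge\exp\Bigl\{-C\ell-\frac{Cn}{\ell|S|}\Bigr\}.
\]
In view of \eqref{shape}, this proves \eqref{goal}.
\end{proof}

\section{Isoperimetry on percolation clusters}\label{sec5}

In this section $G$ is any transitive graph. The proof of Theorem~\ref{thm3} has two inputs. The first says that a set with large $\Phi_Z$ is likely to be approached in many places by the cluster of $Z$. The second limits the number of small cuts in an arbitrary graph.

\subsection{Touching edges}
Fix $p'\in(p_c,p)$ and let $\eta$ be bond percolation with parameter $p'$. Suppose $V\setminus Z$ is finite and $W\subset V\setminus Z$. Let $K_W$ be the set of sites connected to $Z$ by an $\eta$-open path in $V\setminus W$. Let $\Psi(W)$ be the number of edges of $\partial W$ with an endpoint in $K_W$.

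The next lemma is \cite[Proposition~2.1]{DERST} with infinity replaced by a general target set. The proof is the one given there, and we include it because we need uniformity in $Z$.

\begin{lemma}\label{touch}
For each $\epsilon>0$ there is $c_\epsilon>0$, independent of $Z$ and $W$, such that $\PP(\Psi(W)\ge t)\ge e^{-\epsilon t}$ for all integers $0\le t\le c_\epsilon\Phi_Z(W)$.
\end{lemma}

\begin{proof}
Write $\eta$ as the union of independent percolations $\eta_0,\xi,\zeta$ with parameters $p_0,s,s$, where $p_0>p_c$ and $0<s\le p_0$. Let $a=\log(1-s)/\log(1-p_0)\le1$. Choose, in this order:
\begin{itemize}
\item $\kappa>0$ with $\kappa+\sqrt\kappa+\kappa^{a/2}\le1-e^{-\epsilon}$;
\item $r$ such that $B(o,r-1)$ meets an infinite $\eta_0$-cluster with probability at least $1-\kappa$;
\item an upper bound $b$ on the numbers of sites and of edges in $B(o,2r)$;
\item $J$ with $(1-s^b)^J\le\kappa$.
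\end{itemize}
Set $c_\epsilon=1/(2D(bJ+1))$. Let $H$ be $G$ with $W$ deleted, and let $W^+$ be the set of outer neighbors of $W$.

We grow a set $K\subset K_W$ in stages, starting from $K=Z$ and stopping once $|K\cap W^+|\ge t$. A successful stage adds a site of $W^+$ to $K$. At the start of each stage, $\eta_0$ will be unrevealed on edges with no endpoint in $K$, and $\xi$ on edges with at most one endpoint in $K$. The configuration $\zeta$ will have been revealed only inside at most $J$ balls of $H$ of radius $r$ per stage. It suffices to show that each of the first $t$ stages succeeds with conditional probability at least $e^{-\epsilon}$.

For $B\subset H$, consider two increasing events for a fresh $p_0$-percolation. The event $E_1(B)$ is that $B\setminus K$ is connected to $W^+\setminus K$ in $H\setminus K$. The event $E_2(B)$ is that $B$ is connected to $K$ in $H$. We claim that there is a ball $B$ of $H$ of radius $r$, disjoint from all balls examined so far, for which both events have probability at least $1-\sqrt\kappa$.

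Let $X$ consist of $K\cap W^+$ and the sites within $H$-distance $r$ of the examined balls. Then $D|X|\le D(bJ+1)t<\Phi_Z(W)$, so $X$ does not separate $W$ from $Z$. Hence there is a path $v_0,\dots,v_k$ in $H\setminus X$ from $W^+\setminus K$ to $Z$. Let $B_i$ be the ball of $H$ of radius $r-1$ around $v_i$. Either $B_i$ meets $W^+$, or $B_i=B(v_i,r-1)$. In the second case, any infinite path from $B_i$ reaches $W^+\cup K$ before it enters $W$. In both cases $E_1(B_i)\cup E_2(B_i)$ has probability at least $1-\kappa$. By Harris' inequality, one of the two events has probability at least $1-\sqrt\kappa$.

The events $E_1(B_0)$ and $E_2(B_k)$ are certain. So for some $i$, both $E_1(B_i)$ and $E_2(B_{i+1})$ have probability at least $1-\sqrt\kappa$. The ball of radius $r$ around $v_i$ proves the claim.

In one stage, we examine up to $J$ such balls in turn, revealing $\zeta$ inside each, until we find a ball $B$ all of whose edges are $\zeta$-open. This fails with probability at most $\kappa$. We then reveal the union $Q$ of the $\eta_0$-clusters of $B\setminus K$ in $H\setminus K$. It misses $W^+$ with probability at most $\sqrt\kappa$.

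If $B\cap K=\emptyset$, we also reveal $\xi$ on the $m$ edges between $Q$ and $K$. The bound on $E_2(B)$ says that $\EE(1-p_0)^m\le\sqrt\kappa$. By Jensen's inequality, all these edges are $\xi$-closed with probability $\EE(1-s)^m\le\kappa^{a/2}$. If none of these three failures occurs, then $Q\subset K_W$, and we replace $K$ by $K\cup Q$.
\end{proof}

\subsection{Important cuts}
Let $H$ be a locally finite graph on $V$, and let $K\subset V$ have finite complement. Call an $H$-connected set $W\subset V\setminus K$ \emph{important} if every $H$-connected $W'$ with $W\subsetneq W'\subset V\setminus K$ has $|\partial_HW'|>|\partial_HW|$. This notion is due to Marx~\cite{Marx}. The following is a standard form of the bound of Chen, Liu and Lu~\cite{CLL}.

\begin{lemma}\label{imp}
The sum of $4^{-|\partial_HW|}$ over all important sets $W\ni o$ is at most $1$.
\end{lemma}

\begin{proof}
For a nonempty $H$-connected $X\subset V\setminus K$, let $\lambda$ be the minimum of $|\partial_HW|$ over $X\subset W\subset V\setminus K$. We show that the sum over important $W\supset X$ is at most $2^{-\lambda}$. We use induction on $|V\setminus(K\cup X)|$ plus the number of edges meeting $V\setminus K$.

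Let $R$ be a maximal connected minimizer. If $W\supset X$ is important, then
\[
|\partial_H(W\cup R)|\le|\partial_HW|+|\partial_HR|-|\partial_H(W\cap R)|\le|\partial_HW|,
\]
and so $W\supset R$. If $\lambda=0$, this forces $W=R$, and we are done. Otherwise, pick an edge $b\in\partial_HR$ with outer endpoint $v$.

The important sets $W\not\ni v$ remain important in $H-b$, where their boundary is smaller by one and the minimum for $R$ is at least $\lambda-1$. They contribute at most $\frac142^{-(\lambda-1)}$. The important sets $W\ni v$ contain $R\cup\{v\}$, whose minimum is at least $\lambda+1$ by the maximality of $R$. They contribute at most $2^{-\lambda-1}$. The two bounds add up to $2^{-\lambda}$.
\end{proof}

\subsection{Proof of the isoperimetric inequality}
The idea is to open a few touching edges of a set with small open boundary. Lemma~\ref{touch} provides many ways to do so, while Lemma~\ref{imp} limits the number of ways to undo it.

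\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $\mathcal B(n,k)$ be the event that some finite $\omega$-connected $W\subset V\setminus Z$ has $o\in W$, $\Phi_Z(W)\ge n$ and $|\po W|\le k$. It suffices to show that
\begin{equation}\label{B}
\PP\bigl(\mathcal B(n,k)\bigr)\le Ce^{-cn}\qquad\text{for }k\le cn,
\end{equation}
and then to sum over the possible values of $\Phi_Z(W)$. Adding the complement of a large ball to $Z$ can only increase $\Phi_Z(W)$ for the sets $W$ inside that ball. So we may assume that $V\setminus Z$ is finite.

Put $\delta=p-p'$ and couple $\eta$ with $\omega$ so that each edge is, independently, \emph{strong} (open in both) with probability $p'$, \emph{weak} (open only in $\omega$) with probability $\delta$, and closed otherwise.

For $o\in W\subset V\setminus Z$ and $F\subset\partial W$, let $I(W,F)$ be the following event. For every $W'$ with $W\subset W'\subset V\setminus Z$ that contains the outer endpoint of some edge of $F$,
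\[
|F\cap\partial W'|+\bigl|\{b\in\po W'\colon b\text{ has no endpoint in }W\}\bigr|>|F|.
\]
This event is increasing, and it depends only on edges with no endpoint in $W$.

On $\mathcal B(n,k)$, take a maximal set $W$ with the stated properties. Every larger $\omega$-connected subset of $V\setminus Z$ has more than $k$ open boundary edges. Hence $I(W,F)$ occurs with $F=\po W$. It follows that $\PP(\mathcal B(n,k))\le\sum a(W,F)$, where the sum runs over pairs with $\Phi_Z(W)\ge n$ and $|F|\le k$, and
\[
a(W,F)=\PP(W\text{ is $\omega$-connected})\,p^{|F|}(1-p)^{|\partial W|-|F|}\,\PP\bigl(I(W,F)\bigr).
\]

Let $\epsilon=\delta/100$, $t=\lfloor c_\epsilon n\rfloor$ and $m=\lfloor\delta t/(16e)\rfloor$. We may assume that $m\ge1$ and $k\le t/2$. For $F'\subset\partial W\setminus F$ with $|F'|=m$, let $A(W,F,F')$ be the event that
\begin{enumerate}
\item[(1)] $W$ is $\omega$-connected and $I(W,F)$ occurs,
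\item[(2)] the edges of $F\cup F'$ are weak and the rest of $\partial W$ is closed, and
\item[(3)] the outer endpoints of all edges of $F'$ lie in $K_W$.
\end{enumerate}
Both $I(W,F)$ and $\{\Psi(W)\ge t\}$ are increasing in the order closed $<$ weak $<$ strong. Harris' inequality and Lemma~\ref{touch} therefore give
\begin{equation}\label{lower}
\sum_{F'}\PP\bigl(A(W,F,F')\bigr)\ge a(W,F)\,\delta^{|F|+m}\binom{t-k}m e^{-\epsilon t}.
\end{equation}

Let $K$ be the set of sites connected to $Z$ by strong edges. On $A(W,F,F')$, the set $W$ is disjoint from $K$, and we claim that it is important in the open graph relative to $K$. Indeed, a larger $\omega$-connected set $W'$ that avoids $K$ contains no outer endpoint of $F'$. So it contains an outer endpoint of $F$. Its open boundary then includes $F'$ and, by $I(W,F)$, more than $|F|$ other edges.

Given $\omega$ and $W$, the set $F\cup F'=\po W$ can be split into $F$ and $F'$ in at most $2^{|F|+m}$ ways. Lemma~\ref{imp} now implies
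\[
\sum_{W,F,F'}8^{-|F|-m}\,\PP\bigl(A(W,F,F')\bigr)\le1 .
\]
Combining this with \eqref{lower} and $\binom{t-k}m\ge(t/(2m))^m$, we obtain
\[
\PP\bigl(\mathcal B(n,k)\bigr)\le\Bigl(\frac8\delta\Bigr)^k\Bigl(\frac{16m}{\delta t}\Bigr)^me^{\epsilon t}\le\Bigl(\frac8\delta\Bigr)^ke^{-m+\epsilon t}\le C\Bigl(\frac8\delta\Bigr)^ke^{-\delta t/100}.
\]
This proves \eqref{B}.
\end{proof}

\section{Volume of chemical balls}\label{sec6}

Throughout this section $G$ has superpolynomial growth. We will cover a long geodesic with a thin neighborhood by sets with small open boundary. Such sets are rare, and we show that they cannot be abundant along the geodesic.

\subsection{Pockets}
Let $w$ be a large integer, to be fixed later. A \emph{pocket} is a finite $\omega$-connected set $Q$ with $|Q|\ge w$ and $|\po Q|\le D\sqrt{|Q|}$. For a finite set $S$, let $Y(S)$ be the supremum of $\sum_i|Q_i|^{0.9}$ over all families of disjoint pockets that each meet $S$.

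\begin{lemma}\label{pocket}
There is $c_3>0$ such that, for all sufficiently large $w$, all finite $S$ and all $y>0$,
\begin{equation}
\PP\bigl(Y(S)>y\bigr)\le\exp\bigl\{-c_3y+|S|/w\bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta=1/\min\{p,1-p\}$, and let $q(Q)$ be the probability that $Q$ is a pocket. Fix $x\in V$ and $v\ge w$. Closing the open boundary edges of a pocket $Q\ni x$ turns it into the cluster of $x$. By \eqref{vol} and \eqref{CSC}, for large $w$,
\begin{equation}\label{one}
\sum_{Q\ni x,\ |Q|=v}q(Q)\le\PP(|\CC_x|=v)\sum_{i\le D\sqrt v}\binom{Dv}i\beta^i\le e^{-2v^{0.95}}.
\end{equation}

For a family $\mathcal Q$ of disjoint sets, let $\sigma(\mathcal Q)$ be the number of edges that join two different members. These are the only edges on which two of the pocket events both depend. Hence
\begin{equation}\label{prod}
\PP(\text{all members of $\mathcal Q$ are pockets})\le\beta^{\sigma(\mathcal Q)}\prod_{Q\in\mathcal Q}q(Q).
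\end{equation}

Suppose $Y(S)>y$, and take a family with $\sum|Q|^{0.9}>y$. Retain each member $Q$ independently with probability $\rho_Q=\epsilon|Q|^{-0.05}$, where $\epsilon=1/(D\log\beta)$. For the retained family, the mean of $\sum|Q|^{0.95}$ is $\epsilon\sum|Q|^{0.9}$. Since $\rho_Q\rho_{Q'}\le\frac12(\rho_Q^2+\rho_{Q'}^2)$, the mean of $\sigma$ is at most $\frac12D\epsilon^2\sum|Q|^{0.9}$. So some subfamily $\mathcal Q$ satisfies
\[
\sum_{Q\in\mathcal Q}|Q|^{0.95}-\sigma(\mathcal Q)\log\beta\ge\epsilon y/2 .
\]
A union bound over such families, together with \eqref{prod} and \eqref{one}, yields
\[
\PP\bigl(Y(S)>y\bigr)\le e^{-\epsilon y/2}\prod_{Q\cap S\ne\emptyset}\bigl(1+e^{|Q|^{0.95}}q(Q)\bigr)\le\exp\Bigl\{-\frac{\epsilon y}2+|S|\sum_{v\ge w}e^{-v^{0.95}}\Bigr\}.
\]
The last sum is at most $1/w$ for large $w$.
\end{proof}

The next estimate treats sets whose location is not fixed in advance.

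\begin{proposition}\label{fragile}
Let $w$ be sufficiently large and put $\mu=w^{-1/2}$. For all large $N$, with probability at least $1-Ce^{-\mu N}$ there is no $\omega$-connected set $W\ni o$ with
\begin{equation}\label{frag}
|W|=N,\qquad|\po W|\le3D\mu N,\qquad Y(W)>w^{-0.4}N/5 .
\end{equation}
\end{proposition}

\begin{proof}
Let $A=\max\{1,3D/c_1\}$, $t=\lceil A\mu N\rceil$ and $m=\lceil2t/\mu\rceil$. For large $N$ we have $N+m\le4AN$. Call $W$ \emph{enclosed} if it lies in a set $S$ with $|S|\le N+m$ and $|\partial S|<t$.

\smallskip\noindent\emph{Enclosed sets.}
We may take $S$ connected. Such a set $S\ni o$ is determined by exploring it from $o$ and asking, edge by edge, whether the new endpoint lies in $S$. There are fewer than $N+m$ positive answers and fewer than $t$ negative ones. So the number of choices for $S$ is at most
\[
\sum_{i<t}\binom{N+m+t}i\le\exp\bigl\{C\mu N\log(1/\mu)\bigr\},
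\]
with $C$ independent of $w$. Since $Y(S)\ge Y(W)$, Lemma~\ref{pocket} bounds the probability that an enclosed set satisfies \eqref{frag} by
\[
\exp\bigl\{C\mu N\log(1/\mu)-c_3w^{-0.4}N/5+4AN/w\bigr\}.
\]
For large $w$ this is at most $e^{-\mu N}$.

\smallskip\noindent\emph{Other sets.}
Let $Z$ contain each site independently with probability $\mu$, independently of $\omega$. We claim that, for any fixed $W$ of size $N$ that is not enclosed,
\begin{equation}\label{ghost}
\PP\bigl(Z\cap W=\emptyset,\ \Phi_Z(W)\ge t\bigr)\ge\tfrac12(1-\mu)^N\ge\tfrac12e^{-2\mu N}.
\end{equation}
To see this, condition on $Z\cap W=\emptyset$ and reveal further sites one at a time. Let $Z'$ be the part of $Z$ found so far. By submodularity, the minimizers in the definition of $\Phi_{Z'}(W)$ are closed under intersection, so there is a smallest one, $S$.

As long as $\Phi_{Z'}(W)<t$, we have $|S|>N+m$, because $W$ is not enclosed. During the first $m$ steps we can therefore always reveal a new site of $S\setminus W$. If that site belongs to $Z$, then $\Phi_{Z'}(W)$ increases by at least one. A binomial variable with parameters $m$ and $\mu$ is at least $t$ with probability at least $1/2$. This proves \eqref{ghost}.

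Now let $W$ satisfy \eqref{frag} without being enclosed. On the event in \eqref{ghost},
\[
|\po W|\le3D\mu N\le c_1t\le c_1\Phi_Z(W).
\]
We may assume that $c_1$ was decreased slightly, so that \eqref{iso} holds with strict inequality. Then, for each fixed $Z$, Theorem~\ref{thm3} bounds the probability that such a set exists by $Ce^{-c_1t}\le Ce^{-3\mu N}$. Averaging over $Z$ and using \eqref{ghost}, we conclude that a non-enclosed set satisfies \eqref{frag} with probability at most $2Ce^{-\mu N}$.
\end{proof}

\subsection{Proof of the volume bound}

\begin{proof}[Proof of Theorem~\ref{thm4}]
Fix a large $w$. We may assume that $R$ is much larger than $w$. On the event in \eqref{ball}, let $\gamma_0=o,\gamma_1,\dots,\gamma_R$ be a geodesic for the chemical distance.

For each $i$, let $r_i$ be the least $r\ge w$ such that $|\po B_\omega(\gamma_i,r)|\le D|B_\omega(\gamma_i,r)|^{1/2}$. Whenever this inequality fails, the next sphere has more than $|B_\omega(\gamma_i,r)|^{1/2}$ sites, so the square root of the volume grows by at least $1/3$. Hence
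\[
r\le w+3|B_\omega(\gamma_i,r)|^{1/2},\qquad w\le r\le r_i .
\]
As $|B_\omega(\gamma_i,R)|\le R^2/100$, this forces $r_i<R$. Thus $Q_i=B_\omega(\gamma_i,r_i)$ is a pocket, and $r_i\le w+3\sqrt{|Q_i|}$.

Choose a minimal family of intervals $[i-r_i,i+r_i]$ that covers $\{0,\dots,R\}$, and keep only the corresponding pockets. They cover $\gamma$. Taking every other interval splits the family into two families of disjoint intervals. Since $\gamma$ is a geodesic, disjoint intervals give disjoint pockets.

Call a pocket \emph{large} if it has more than $w^4$ sites, and \emph{small} otherwise. A large pocket has $2r_i+1\le7\sqrt{|Q_i|}$. We distinguish two cases.

\smallskip\noindent\emph{Case 1: $\sum_{\mathrm{large}}\sqrt{|Q_i|}>R/w$.}
One of the two families shows that $Y(\gamma)>w^{1.6}R/(2w)$. There are at most $D^R$ possible paths $\gamma$. By Lemma~\ref{pocket}, this case has probability at most
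\[
D^R\exp\bigl\{-c_3w^{0.6}R/2+R+1\bigr\}\le e^{-R},
\]
provided $w$ is large enough.

\smallskip\noindent\emph{Case 2: $\sum_{\mathrm{large}}\sqrt{|Q_i|}\le R/w$.}
Let $W$ be the union of $\gamma$ and the small pockets, and put $N=|W|\ge R$. This set is $\omega$-connected. At most $7R/w$ sites of $\gamma$ lie outside the small pockets, so
\[
N/2\le\sum_{\mathrm{small}}|Q_i|\le2N .
\]
Since every pocket has at least $w$ sites,
\[
|\po W|\le\frac{7DR}w+D\sum_{\mathrm{small}}\sqrt{|Q_i|}\le\frac{7DN}w+\frac{2DN}{\sqrt w}\le3D\mu N .
\]
The small pockets in one of the two families have total size at least $N/4$. Each has at most $w^4$ sites, so $Y(W)\ge w^{-0.4}N/4$. Thus $W$ satisfies \eqref{frag}. By Proposition~\ref{fragile}, this case has probability at most $\sum_{N\ge R}Ce^{-\mu N}\le Ce^{-cR}$.

\smallskip
This proves \eqref{ball}. On the event in \eqref{rad}, either the event in \eqref{ball} occurs or $R^2/100<|\CC_o|<\infty$. By \eqref{vol} and \eqref{CSC}, the latter has probability at most $Ce^{-cR}$.
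\end{proof}

\end{document}
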